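\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{conjecture}[equation]{Conjecture}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Qbar}{\bar{\QQ}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\hhat}{\hat h}
\newcommand{\ur}{\mathrm{ur}}
\newcommand{\supp}{\operatorname{Supp}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{Orbit relations and unlikely intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the parameters $c$ at which a fixed finite set of points satisfies two independent orbit relations under $z^d+c$. When $d$ is a prime power and the points are non-negative integers, we prove that there are only finitely many such parameters. This is the Zilber--Pink statement for these families; the theorem of Baker and DeMarco covers the case in which both relations express preperiodicity. For arbitrary $d$ and algebraic points, we prove finiteness whenever one of the relations is preperiodicity, or merely small height, apart from one real configuration in degree $2$. In general the parameters in question do not have small height. The proofs combine equidistribution with the geometry of generalized Mandelbrot sets and a $p$-adic analysis near postcritically finite parameters.
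\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of main results}

Fix an integer $d\ge2$ and put $f_c(z)=z^d+c$. Two points $a,b\in\CC$ \emph{collide} at the parameter $c$ if $f_c^n(a)=f_c^m(b)$ for some $n,m\ge0$, that is, if they lie in the same grand orbit of $f_c$. Preperiodicity of a point and collision of two points are the two kinds of \emph{orbit relation}. Each of them is one condition on $c$, so two independent relations should rarely hold together. Baker and DeMarco \cite{BD} proved this when both relations are of the first kind. Our main result allows all relations.

\begin{theorem}\label{Main}
Let $d$ be a prime power and let $A$ be a finite set of non-negative integers. For all but finitely many $c\in\CC$, none of the following occurs under $z^d+c$:
\begin{enumerate}
\item two points of $A$ are preperiodic;
\item one point of $A$ is preperiodic and two others collide;
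\item two different pairs of points of $A$ collide.
\end{enumerate}
\end{theorem}

The pairs in (3) may overlap. Equivalently, for all but finitely many $c$, the set $A$ meets at least $|A|-1$ distinct grand orbits of non-preperiodic points. This number is optimal, because each point is preperiodic for infinitely many $c$.

Case (1) is due to Baker and DeMarco. We treat case (2) in every degree, for algebraic points, and with preperiodicity weakened to smallness of the canonical height $\hhat_c$ of $f_c$.

\begin{theorem}\label{Mixed}
Let $d\ge2$, and let $a,b,s\in\Qbar$ have distinct $d$-th powers. If $d=2$, assume that no embedding $\Qbar\to\CC$ sends $s^2$ to a real number and $a^2,b^2$ to a pair of complex conjugates. Then there is $\varepsilon>0$ such that $a$ and $b$ collide at only finitely many $c\in\Qbar$ with $\hhat_c(s)<\varepsilon$.
\end{theorem}

Both theorems are cases of the following statement, which is what the Zilber--Pink principle predicts for this family.

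\begin{conjecture}\label{ZP}
The conclusion of Theorem \ref{Main} holds for every $d\ge2$ and every finite set $A\subset\CC$ whose elements have distinct $d$-th powers.
\end{conjecture}

We do not prove Conjecture \ref{ZP} in full. Our treatment of case (3) uses in an essential way that $d$ is a prime power and that the points are integers, and Theorem \ref{Mixed} leaves out transcendental points and one real configuration. The proofs are not effective.

\subsection{Motivation and historical background}

The theorem of Baker and DeMarco was modeled on a theorem of Masser and Zannier \cite{MZ}: two independent sections of the Legendre family of elliptic curves are simultaneously torsion at only finitely many parameters. Barroero and Capuano \cite{BC} extended the latter from torsion to arbitrary linear relations, as had been done for curves in tori in \cite{BMZ,Maurin}. They showed that any number of independent sections satisfy two independent relations at only finitely many parameters. Theorem \ref{Main} is the corresponding step in dynamics.

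The work that followed \cite{BD} has mostly concerned parameters of small height; see \cite{BD2,GHT,FG,JX} and, for recent developments, \cite{DM}. Ghioca and Shadgar \cite{GS} study parameters at which several orbits hit a common marked target, and such parameters also have small height. Ghioca and Nguyen \cite{GN} study relations of Zilber--Pink type for fixed polynomials and periodic subvarieties, and Schmidt \cite{Schmidt} studies grand orbits of a fixed polynomial by means of B\"ottcher coordinates.

A relation such as $f_c^n(a)=f_c^n(b)$ is of a different nature. It forces $\hhat_c(a)=\hhat_c(b)$, and by \cite{BD} this common value is then bounded away from zero, with finitely many exceptions. So the solutions are not small points. The method of \cite{BC} is not available either. It begins with a bound on the height of the solutions and a lower bound on their degree, whereas in dynamics even the height bound is a conjecture, made and proved in special cases in \cite{DGKNTY}. To our knowledge, Theorem \ref{Main} is the first finiteness theorem which covers all orbit relations in a non-constant family of maps not coming from an algebraic group.

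\subsection{Brief overview of the proofs}

Suppose that $a$ and $b$ collide at $c$ and escape to infinity at some place. Then the ratio of their B\"ottcher coordinates is a root of unity. At an archimedean place this confines $c$ to a union of analytic arcs. We show that the equilibrium measure of a generalized Mandelbrot set gives no mass to such arcs, unless the Julia sets along them are real. The argument is a blow-up, in the spirit of the similarity theorems of \cite{Tan,FG,JX}. Together with a non-archimedean counterpart, it shows that smallness of $s$ forces smallness of $a$. This contradicts \cite{BD} and proves Theorem \ref{Mixed}.

For Theorem \ref{Main}, it then remains to rule out two relations of the form $f_c^n(a)=f_c^{n+k}(b)$ with $k$ fixed. Let $d$ be a power of $p$.

\medskip\noindent
{\bf Case 1:} $k\ge1$ or $a\not\equiv b \pmod p$. Then $c$ is highly ramified at $p$, as in the Eisenstein arguments for postcritically finite maps \cite{Buff}. We conclude by irreducibility, or by counting rational points on an analytic arc as in \cite{PZ}.

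\medskip\noindent
{\bf Case 2:} $k=0$ and $a\equiv b\pmod p$. Here we have neither a height bound nor a useful lower bound for the degree. However, $c$ is $p$-adically very close to a parameter $c_0$ at which the critical point is periodic. Each relation yields a formula for $c-c_0$, and we prove that two different relations never yield the same value. The reasoning is reminiscent of Buium's $p$-adic approach to the Manin--Mumford conjecture \cite{Buium}.

\section{Potential theory background}

\subsection{Escape rates and heights}

Write $x_n(a)=x_n(a;t)=f_t^n(a)$. For $n\ge1$ this is a monic polynomial in $t$ of degree $d^{n-1}$. If $a$ lies in a number field $K$ and $v$ is a place of $K$, set
\[
G_{a,v}(t)=\lim_{n\to\infty}d^{-n}\log^+|x_n(a;t)|_v\qquad(t\in\CC_v).
\]
The difference $G_{a,v}(t)-\frac1d\log^+|t|_v$ is bounded, and it vanishes if $v$ is finite and $|a|_v\le1$. The canonical height $\hhat_c(a)$ is the sum over $v$, with weights $[K_v:\QQ_v]/[K:\QQ]$, of the average of $G_{a,v}$ over the conjugates of $c$ over $K$. In particular $\hhat_c(a)-\hhat_c(b)$ is bounded as a function of $c$.

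We drop $v$ when the place is understood. Over $\CC$, put $M_a=\{t:G_a(t)=0\}$. We use the following results from \cite[\S2.3, \S3.1, \S4.2]{BD}, where the escape rate is normalized to be $d$ times ours.

\begin{theorem}[Baker--DeMarco]\label{BDthm}
\begin{enumerate}
\item For $a\in\CC$, the set $M_a$ is compact with connected complement. The function $G_a$ is continuous and subharmonic, and harmonic off $M_a$. The equilibrium measure $\mu_a$ of $M_a$ is a positive multiple of $\Delta G_a$ and has support $\partial M_a$.
\item If $a\in K$, and $c_i\in\Qbar$ are distinct with $\hhat_{c_i}(a)\to0$, then at each archimedean place the conjugates of $c_i$ over $K$ become equidistributed with respect to $\mu_a$.
\item If $a,b\in\Qbar$ and $a^d\ne b^d$, there is $\varepsilon>0$ such that $\hhat_c(a)+\hhat_c(b)\ge\varepsilon$ for all but finitely many $c\in\Qbar$.
\end{enumerate}
\end{theorem}

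Since $G_a$ is continuous, $\mu_a$ has no atoms.

\subsection{Collisions}

\begin{lemma}\label{polyind}
If $r$ points $u$ have distinct $d$-th powers, $n\ge1$ and $d^{n-1}\ge r-1$, then the $r$ polynomials $x_n(u)$ are linearly independent.
\end{lemma}

\begin{proof}
Let $N=d^{n-1}$. The only monomial of total degree at least $N$ in $f_t^{n-1}(z)$ is $z^N$. Taylor expansion at $z=t$ gives $x_n(u)=\sum_{j=0}^Nu^{dj}P_j(t)$ with $\deg P_j=N-j$. Now use the Vandermonde determinant.
\end{proof}

Let $a^d\ne b^d$ and $k\ge0$. We say that $(a,b)$ has a collision of \emph{offset} $k$ at $c$ if $x_{n+1}(a;c)=x_{n+k+1}(b;c)$ for some $n\ge0$. The least such $n$ is the \emph{level}. Every collision has this form, after exchanging $a$ and $b$ if necessary. The polynomial $x_{n+1}(a)-x_{n+k+1}(b)$ is nonzero, so only finitely many $c$ have a given offset and level. If the level is $n\ge1$, then
\begin{equation}\label{coll}
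x_n(a;c)=\zeta\,x_{n+k}(b;c)\qquad\text{for some }\zeta\ne1\text{ with }\zeta^d=1.
\end{equation}
A collision of offset $k$ implies $G_a(c)=d^kG_b(c)$ at every place. For algebraic $a,b$ it follows that
\begin{equation}\label{offset}
\hhat_c(a)=d^k\,\hhat_c(b)\qquad\text{and}\qquad(d^k-1)\,\hhat_c(b)\le C(a,b).
\end{equation}

\subsection{B\"ottcher coordinates}

Over $\CC$, the B\"ottcher coordinate
\[
\phi_t(z)=z\prod_{n\ge0}\bigl(1+t/f_t^n(z)^d\bigr)^{1/d^{n+1}}
\]
is holomorphic in $(t,z)$ and injective in $z$ for $|z|>C\max(1,|t|^{1/d})$. It conjugates $f_t$ to $z^d$, and it is real when $t$ and $z$ are real.

Let $a^d\ne b^d$, and suppose that $G_a$ and $G_b$ are positive at $t_0$. For a large $j$, the function
\begin{equation}\label{psi}
\psi(t)=\phi_t(x_j(a;t))\big/\phi_t(x_{j+k}(b;t))
\end{equation}
is holomorphic near $t_0$, and $\log|\psi|=d^j(G_a-d^kG_b)$. For $n\ge j$, we have $x_n(a;t)=x_{n+k}(b;t)$ if and only if $\psi(t)^{d^{n-j}}=1$. Hence \emph{$\psi$ is not identically equal to a root of unity}. If $a^d$ and $b^d$ are real, then $\psi$ is real on the real axis.

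The function $\log(\phi_t(z)/z)$ is a series with rational coefficients in the monomials $t^iz^{-l}$ with $i\ge1$ and $l\ge di$. Expanding at $z=t$, we find for large $|t|$ that
\begin{equation}\label{expansion}
\log\frac{\phi_t(t+a^d)}{t}=\sum_{j\ge0}a^{dj}\Lambda_j(t),\qquad dG_a(t)=\log|t|+\Re\sum_{j\ge0}a^{dj}\Lambda_j(t).
\end{equation}
Here $\Lambda_j\in t^{-1}\QQ[[t^{-1}]]$, and $\Lambda_j=(-1)^{j-1}t^{-j}/j+O(t^{-j-1})$ for $j\ge1$.

\section{Generalized Mandelbrot sets}

\subsection{The archimedean case}

We use a theorem of Eremenko and van Strien \cite{EvS}: if a nonempty relatively open subset of the Julia set of a rational map lies in a smooth curve, then the whole Julia set lies in a circle or a line.

\begin{proposition}\label{arc}
Let $a\in\CC$ and let $\gamma\subset\CC$ be an open real-analytic arc with $\mu_a(\gamma)>0$. Then $d=2$, the number $a^2$ is real, and $\gamma$ contains an interval of $(-\infty,-2)$.
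\end{proposition}

\begin{proof}
By standard differentiation theorems, $\mu_a$-almost every $t_0\in\gamma$ has the following properties: $G_a(t_0)=0$, $\mu_a(B(t_0,r))\ge r^3$ for all small $r$, and
\begin{equation}\label{density}
\mu_a(B(t_0,r)\smallsetminus\gamma)=o\bigl(\mu_a(B(t_0,r))\bigr)\qquad(r\to0).
\end{equation}
Fix such a point, and let $S(r)$ be the maximum of $G_a$ on $|t-t_0|\le r$. Jensen's formula gives $\mu_a(B(t_0,3r/2))\le CS(2r)$. So $S(r)$ is not $O(r^4)$, and there are $r_i\to0$ with $S(2r_i)\le16S(r_i)$. Choose $n_i$ with $1\le d^{n_i}S(r_i)<d$, and put
\[
F_i(z)=x_{n_i}(a;t_0+r_iz)\qquad(|z|<2).
\]

Let $g_t(z)$ be the escape rate of $z$ under $f_t$; it is continuous in $(t,z)$. We have
\[
g_{t_0+r_iz}(F_i(z))=d^{n_i}G_a(t_0+r_iz)\le16d.
\]
Thus the $F_i$ are uniformly bounded, and we may assume that they converge to a holomorphic function $F$. The function $g_{t_0}\circ F$ vanishes at $0$ and is at least $1$ somewhere on $|z|\le1$. So $F$ is non-constant, and $F^{-1}(J)$ meets $|z|\le1$, where $J$ is the Julia set of $f_{t_0}$.

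The measure $\Delta(g_{t_0}\circ F)$ has support $F^{-1}(J)$. It is the limit of the rescaled measures $d^{n_i}\Delta G_a$. These have bounded mass on $|z|<3/2$, and by \eqref{density} their mass off the rescaled arc tends to zero. Hence $F^{-1}(J)\cap\{|z|<3/2\}$ lies in a line. As $J$ is perfect, this set contains a point where $F'\ne0$. By \cite{EvS}, $J$ lies in a circle or a line.

This circle or line is invariant under the $d$-th roots of unity, since $J$ is. So it is a circle centered at $0$, or $d=2$ and it is a line through $0$. Since $f_{t_0}(J)=J$ is infinite, the first case forces $t_0=0$, and the second forces the line to be $\RR$ and $t_0$ to be real. It is classical that $J\subset\RR$ then means $t_0\le-2$. In that case the filled Julia set equals $J$, so $a^2+t_0\in\RR$.

Since $\mu_a$ has no atoms, we conclude that $d=2$, that $a^2\in\RR$, and that $\gamma$ contains uncountably many points of $(-\infty,-2)$. Being analytic, $\gamma$ contains an interval of them.
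\end{proof}

\subsection{The non-archimedean case}

\begin{proposition}\label{nonarch}
Let $v$ be a finite place, let $a,b,s\in\CC_v$ with $a^d\ne b^d$, and fix $k\ge0$ and $\eta>0$. There is $\eta'>0$ such that $(a,b)$ has a collision of offset $k$ at only finitely many $t\in\CC_v$ with $G_s(t)<\eta'$ and $G_a(t)>\eta$.
\end{proposition}

\begin{proof}
Put $R(t)=\max(1,|t|^{1/d})$, so that $|f_t(z)|=|z|^d$ when $|z|>R(t)$. Put $\eta_0=d^{-k}\eta$.

\medskip
{\bf Claim:} There are $\eta'>0$, $\vartheta<1$, $j_0\ge1$ and finitely many discs covering $\{G_s<\eta'\}$ with the following property. If $t,t'$ lie in one of the discs, $u\in\{a,b\}$ and $G_u(t)>\eta_0$, then for all $j\ge j_0$,
\begin{equation}\label{variation}
|x_j(u;t')|>R(t'),\qquad|x_j(u;t')-x_j(u;t)|\le\vartheta\,|x_j(u;t)|.
\end{equation}

It suffices to obtain \eqref{variation} on the whole disc for one $j\le j_0$, with the radius of the disc at most $\vartheta|x_j(u;t)|$. The inequalities then persist by induction on $j$.

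Suppose that $|s|\le1$. Then $\{G_s<\eta'\}$ is the disc $|t|<e^{d\eta'}$. Take $\eta'\le\eta_0$, so that only points with $|u|>1$ matter. If $e^{d\eta'}<|u|^d$ for these points, then $j=1$ works.

Suppose that $|s|=R>1$. For $l\ge1$, the set $Z_l=\{t:|x_l(s;t)|\le R\}$ is a finite union of closed discs, and it contains $\{G_s<d^{-l}\log R\}$. On $Z_l$ we have $|t|=R^d$ and $|x_j(s;t)|=R$ for $1\le j<l$. Set
\[
\Phi(\delta)=\max_{1\le i\le d}\Bigl|\binom di\Bigr|R^{d-i}\delta^i,\qquad\rho_*=\max\{\delta\ge0:\Phi(\delta)\le\delta\}\le1.
\]
The map $z^d$ sends a disc of radius $\delta$ with center $z_0$ to a disc of radius at most $\Phi(\delta)$ if $|z_0|\le R$, with equality if $|z_0|=R$. The ratio $\Phi(\delta)/\delta$ is non-decreasing. If a disc in $Z_l$ has radius $\rho>\rho_*$, then by induction its image under $x_l(s)$ has radius $\Phi^{\circ(l-1)}(\rho)$, which must be at most $R$. Hence, for any $\rho_1>\rho_*$, all the discs of $Z_l$ have radius less than $\rho_1$ once $l$ is large.

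Let $t\in Z_l$ satisfy $G_u(t)>\eta_0$. The first $j\ge1$ with $|x_j(u;t)|>R$ is at most some $j_0=j_0(\eta_0,R)$. On the disc containing $t$ we have $|x_j(u;t')-x_j(u;t)|\le m_j$, where $m_1=\rho_1$ and $m_{i+1}=\max(\rho_1,\Phi(m_i))$. Each $m_i$ tends to $\rho_*$ as $\rho_1\to\rho_*$. So we can choose $\rho_1$ with $m_i\le R^{1/2}$ for all $i\le j_0$. This proves the Claim, with $\vartheta=R^{-1/2}$.

\medskip
Now consider one of the discs, and suppose that it contains a collision parameter $t$ with $G_a(t)>\eta$. Then $G_b(t)>\eta_0$. Put $w_j=x_j(a)/x_{j+k}(b)$, and choose $n\ge j_0$ with $w_n(t)=1$. By \eqref{variation}, throughout the disc we have $|w_n-1|\le\vartheta$, and $|w_{j+1}-1|=|w_j^d-1|$ for $j\ge n$.

If $|w-1|\le\vartheta$, then $|w^d-1|\le\max(|d|,\vartheta)|w-1|$. If $|w-1|<|d|$, then $|w^d-1|=|d||w-1|$. So there is $n_1$ such that $|w_{j+1}-1|=|d||w_j-1|$ throughout the disc for all $j\ge n_1$. Every collision parameter of offset $k$ in the disc is therefore a root of the nonzero polynomial $x_{n_1}(a)-x_{n_1+k}(b)$.
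\end{proof}

\subsection{Integer points}

We return to $\CC$. The reality statement in the next lemma is known; compare \cite{Huguin}.

\begin{lemma}\label{integers}
Let $a\ge2$ be an integer.
\begin{enumerate}
\item If $d\ge3$, then $M_a\cap M_b=\emptyset$ for every integer $b$ with $0\le b<a$.
\item If $d=2$, then $M_a$ is a totally disconnected subset of $(-\infty,-2]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $t\in M_a\cap M_b$, and define $R\ge1$ by $R^d-R=|t|$. Points with $|z|>R$ escape, so $a\le R$ and $|b^d+t|\le R$. Hence $a^d-2a\le R^d-2R\le(a-1)^d$. But $a^d-(a-1)^d\ge3a^2-3a+1>2a$.

(2) For $t\le-2$, let $\beta(t)\ge2$ be the larger fixed point of $f_t$. The inverse branches $z\mapsto\pm\sqrt{z-t}$ preserve $[-\beta,\beta]$. Apply $n-1$ of them to $0$, with prescribed signs. We obtain a continuous function $P(t)\in[-\beta(t),\beta(t)]$. The difference $a^2+t-P(t)$ is non-negative at $t=-2$ and negative near $-\infty$, so it vanishes somewhere. At such a parameter, $x_n(a)=0$. Moreover $x_1(a),\dots,x_{n-1}(a)$ are nonzero, because $0$ is not periodic, and they have the prescribed signs. We have thus found $2^{n-1}$ distinct roots of $x_n(a)$. So all its roots lie in $(-\infty,-2]$.

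On an open set which avoids $0$ and the roots of all the $x_n(a)$, the functions $x_n(a)/t$ with $n\ge2$ omit $0$, $1$ and $\infty$. By Montel's theorem, such a set does not meet $\partial M_a$. As $0\notin M_a$, every point of $\partial M_a$ is a limit of roots. Thus $M_a=\partial M_a\subset(-\infty,-2]$. A root $t<-2$ is not in $M_a$, since $0$ escapes under $f_t$. So $M_a$ contains no interval.
\end{proof}

\begin{lemma}\label{greenind}
Let $A$ be a finite set of non-negative integers. The functions $G_a$, $a\in A$, are linearly independent over $\RR$ on every disc on which they are all positive.
\end{lemma}

\begin{proof}
Suppose that $\sum_{a\in A}\lambda_aG_a=0$ on such a disc. We may assume that $A\neq\emptyset$ and that all $\lambda_a\ne0$. Let $W$ be the component containing the disc of the complement of $\bigcup_{a\in A\cap\{0,1\}}M_a$, and let $Y$ be the union of the remaining sets $M_a$. Then $W\smallsetminus Y$ is connected. For $d=2$, this is because $Y$ is compact and totally disconnected. For $d\ge3$, it follows from Lemma \ref{integers}(1) and Janiszewski's theorem, since each $M_a$ has connected complement. So the relation holds on $W\smallsetminus Y$.

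If $W$ is unbounded, then \eqref{expansion} gives $\sum_a\lambda_aa^{dj}=0$ for all $j\ge0$, which is impossible. Hence $W$ is bounded, and $A$ contains both $0$ and $1$. By the maximum principle there is $t_0\in\partial W$ with $G_1(t_0)>0$. Then $t_0\in M_0$. Also $t_0\notin Y$, because $M_0\cap(-\infty,-2]=\{-2\}\subset M_1$ when $d=2$. So there are a disc $B$ centered at $t_0$ and a harmonic function $g$ on $B$ such that $G_0=g$ on $W\cap B$. Note that $g=0$ on $\partial W\cap B$, and that $\partial W\cap B\subset M_0$.

If $\partial W\cap B$ contained no arc of the analytic curve $\{g=0\}$, it would be totally disconnected. Then $W$ would be dense in $B$, and the non-constant function $g$ would have a minimum at $t_0$. So $\partial W$ contains an analytic arc $\gamma$, along which we may assume $\nabla g\ne0$. Near $\gamma$ we have $\{g>0\}\subset W$. Thus $G_0-g^+$ is non-negative, vanishes on $\{g\ge0\}$, and is subharmonic on $\{g<0\}$. It is therefore subharmonic, and $\Delta G_0(\gamma)\ge\Delta g^+(\gamma)>0$. Since $\gamma\subset M_0$, this contradicts Proposition \ref{arc}.
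\end{proof}

\section{Proof of Theorem \ref{Mixed}}

Suppose that $a$ and $b$ collide at distinct parameters $c_i\in\Qbar$ with $\hhat_{c_i}(s)\to0$. By Theorem \ref{BDthm}(3), the heights $\hhat_{c_i}(a)$ and $\hhat_{c_i}(b)$ are bounded away from $0$ for large $i$. By \eqref{offset}, the offsets are bounded. After passing to a subsequence and possibly exchanging $a$ and $b$, we may assume that $(a,b)$ has a collision of fixed offset $k$ at every $c_i$. The same is then true at every conjugate of $c_i$ over $K=\QQ(a,b,s)$. We will reach a contradiction by showing that $\hhat_{c_i}(a)\to0$.

At all but finitely many places, $G_{a,v}=G_{s,v}$. At each of the others, $G_{a,v}\le G_{s,v}+C_v$. So it is enough to prove that, for each $v$ and each $\eta>0$, the proportion of conjugates of $c_i$ with $G_{a,v}>\eta$ tends to $0$.

\medskip
{\bf Case 1:} $v$ is finite.

\smallskip
The average of $G_{s,v}$ over the conjugates tends to $0$. Hence so does the proportion with $G_{s,v}\ge\eta'$, for any $\eta'>0$. Now apply Proposition \ref{nonarch}.

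\medskip
{\bf Case 2:} $v$ is archimedean.

\smallskip
Let $\Sigma\subset\CC$ be the closure of the set of parameters at which $(a,b)$ has a collision of offset $k$. By Theorem \ref{BDthm}(2), the measure $\mu_s$ is supported on $\Sigma$, and it suffices to show that $\mu_s(\Sigma\cap\{G_a>0\})=0$.

Near a point of $\Sigma\cap\{G_a>0\}$, the function $\psi$ of \eqref{psi} takes a root of unity as a value, so it is not constant. There, $\Sigma$ lies in $\{|\psi|=1\}$, which is locally the union of a point and finitely many analytic arcs. Suppose that one of these arcs has positive measure. By Proposition \ref{arc}, we have $d=2$ and $s^2\in\RR$, and
\begin{equation}\label{realarc}
G_a=2^kG_b>0
\end{equation}
on an interval of $(-\infty,-2)$.

If $a^2$ and $b^2$ were both real, then $\psi$ would be real of modulus $1$ on an interval. It would then be identically $\pm1$, which is impossible. So $u^2\notin\RR$ for some $u\in\{a,b\}$. The filled Julia set is real for $t\le-2$, so $G_u>0$ on $(-\infty,-2]$. Since $G_a$ and $G_b$ are continuous, and real-analytic where they are positive, \eqref{realarc} persists all the way to $-\infty$. By \eqref{expansion}, we get $k=0$ and $\Re a^{2j}=\Re b^{2j}$ for all $j$. Taking $j=1,2$ shows that $a^2$ and $b^2$ are complex conjugates. This was excluded, and the proof is complete.
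\qed

\section{Proof of Theorem \ref{Main}}

From now on $d=p^\kappa$ with $p$ prime, and $a,b,a',b'$ are non-negative integers. Let $v$ be the valuation on $\Qbar_p$ with $v(p)=1$. Let $\OO$ be the ring of integers of the maximal unramified extension $\QQ_p^\ur$, and let a bar denote reduction modulo the maximal ideal. For integers $u,u'$, induction on $n$ gives the following congruences in $\ZZ[t]$:
\begin{equation}\label{cong}
\begin{gathered}
x_n(u)\equiv u+S_n(t)\pmod p,\qquad S_n(t)=t+t^d+\dots+t^{d^{n-1}},\\
\partial_tx_n(u)\equiv1\pmod d\qquad(n\ge1),\\
x_n(u)\equiv x_n(u')\pmod{pd^n}\qquad\text{if }u\equiv u'\pmod p.
\end{gathered}
\end{equation}

\subsection{Three types of collision}

Fix $a\ne b$, $k\ge0$ and $\zeta\ne1$ with $\zeta^d=1$. For $n\ge2$, we study the roots of
\[
P_n=x_n(a)-\zeta x_{n+k}(b)\in\ZZ[\zeta][t].
\]
Recall that $1-\zeta$ is a uniformizer of $\QQ_p^\ur(\zeta)$, and that $0<v(1-\zeta)\le1$.

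\begin{lemma}\label{types}
\begin{enumerate}
\item[(I)] Let $k=0$ and $a\not\equiv b\pmod p$. Then $P_n$ is irreducible over $\QQ(\zeta)$, and its roots have valuation $-v(1-\zeta)/d^{n-1}$.
\item[(II)] Let $k\ge1$. Then the roots of $P_n$ are algebraic integers, and their complex absolute values are bounded independently of $n$. All but at most $d^{k-1}$ of its roots in $\Qbar_p$ have degree at least $d^n-1$ over $\QQ_p^\ur(\zeta)$.
\item[(III)] Let $k=0$ and $a\equiv b\pmod p$. Then the roots of $P_n$ are algebraic integers with complex absolute values $O(d^n)$. Its roots in $\Qbar_p$ lie in $\OO[\zeta]$, have distinct reductions, and satisfy $v(x_n(b))\ge n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(I) The leading coefficient of $P_n$ is $1-\zeta$, and $P_n\equiv a-b$ modulo $1-\zeta$. So the reversed polynomial is Eisenstein.

(II) The leading coefficient is $-\zeta$. The complex roots satisfy $G_a=d^kG_b$, so they are bounded. By \eqref{cong}, $P_n\equiv(a-b-S_k)^{d^n}$ modulo $1-\zeta$. The polynomial $a-b-S_k$ has $d^{k-1}$ simple roots in $\bar\FF_p$, and each of them lifts to some $c_1\in\OO$ with $x_k(b;c_1)=a$. Write $P_n(c_1+T)=\sum p_jT^j$. Then $p_j$ is divisible by $1-\zeta$ for $j<d^n$, and $p_{d^n}$ is a unit.

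At $c_1$ the orbits $x_j(a)$ and $x_{j+k}(b)$ coincide. So the difference of their derivatives in $t$ is multiplied by $dx_j(a)^{d-1}$ at each step. Hence $p_1\equiv(1-\zeta)\partial_tx_n(a;c_1)$ modulo $d^n$, and $v(p_1)=v(1-\zeta)$. Also $p_0=(1-\zeta)x_n(a;c_1)$.

If $x_n(a;c_1)$ is a unit, the Newton polygon shows that the $d^n$ roots congruent to $c_1$ satisfy $v(T)=v(1-\zeta)/d^n$. Otherwise, all but one of them satisfy $v(T)=v(1-\zeta)/(d^n-1)$.

(III) The polynomial $P_n/(1-\zeta)=x_n(b)+(x_n(a)-x_n(b))/(1-\zeta)$ is monic and has coefficients in $\ZZ[\zeta]$. By \eqref{cong}, it is congruent to $x_n(b)$ modulo $d^n$, and its reduction is separable. This gives all the assertions except the complex bound. For that, note that near $\infty$,
\[
\psi(t)=\phi_t(t+a^d)/\phi_t(t+b^d)=1+(a^d-b^d)t^{-1}+O(t^{-2}).
\]
At a large root of $P_n$, the value of $\psi$ is a $d^n$-th root of unity other than $1$. So $|\psi-1|\ge d^{-n}$, and $|t|=O(d^n)$.
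\end{proof}

Accordingly, we call a collision \eqref{coll} of type I, II or III.

\subsection{Large Galois orbits}

\begin{proposition}\label{typeII}
Let $a\ne b$, $a'\ne b'$ and $\{a,b\}\ne\{a',b'\}$. Fix $k,k'\ge1$. There are only finitely many $c$ at which $(a,b)$ and $(a',b')$ have collisions of offsets $k$ and $k'$, respectively.
\end{proposition}

\begin{proof}
Suppose that there are infinitely many such parameters $c_i$. Their levels $n_i,n_i'$ tend to infinity, and we may assume that the roots of unity in \eqref{coll} are fixed. By Lemma \ref{types}(II), the $c_i$ are algebraic integers with bounded conjugates, so their degrees tend to infinity. The same lemma, applied to a non-exceptional conjugate, then gives
\begin{equation}\label{degree}
[\QQ(c_i):\QQ]\ge N_i/2d,\qquad\text{where }N_i=d^{\max(n_i,n_i')+1}.
\end{equation}
Pass to a subsequence along which the uniform measures on the conjugates of $c_i$ over $\QQ$ converge to a measure $\nu$. Then $\hhat_{c_i}(a)\to\int G_a\,d\nu$. By \eqref{offset} and Theorem \ref{BDthm}(3), this limit is positive. So $\nu(\{G_a>0\})>0$.

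Near a point of $\supp\nu\cap\{G_a>0\}$, the function $\psi$ attached to $(a,b,k)$ is non-constant, and $\psi^{N_i}=1$ at the conjugates of $c_i$. So a disc of small radius $r$ contains $O(1+rN_i)$ conjugates. By \eqref{degree}, $\nu$ has no atoms in $\{G_a>0\}$. The real points of $\supp\nu\cap\{G_a>0\}$ satisfy $\psi=\pm1$, so they form a discrete set. We may therefore choose a non-real $t_0\in\supp\nu$ with $G_a(t_0)>0$ and $\psi'(t_0)\ne0$.

By symmetry, we may assume from the outset that $\{a',b'\}\ne\{0,1\}$. Then $M_{a'}\cap M_{b'}\subset\RR$ by Lemma \ref{integers}. Since $G_{a'}=d^{k'}G_{b'}$ on $\supp\nu$, both functions are positive at $t_0$. So the function $\tilde\psi$ attached to $(a',b',k')$ is also defined near $t_0$.

Use $w=\frac1{2\pi i}\log\psi$ as a local coordinate, and write $\frac1{2\pi i}\log\tilde\psi=F(w)$. At the conjugates of $c_i$, both $w$ and $F(w)$ lie in $N_i^{-1}\ZZ$. Hence $F$ is real on the real axis.

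If $F$ is not affine, we can move $t_0$ slightly within $\supp\nu$ so that $F''\ne0$ near the corresponding value of $w$. By Jarn\'ik's theorem \cite{Jarnik}, a strictly convex arc contains only $O(N_i^{2/3})$ points of $N_i^{-1}\ZZ^2$. But by \eqref{degree}, each neighborhood of $t_0$ contains at least a fixed positive multiple of $N_i$ conjugates. So $F$ is affine, and
\[
G_{a'}-d^{k'}G_{b'}=\lambda\,(G_a-d^kG_b)
\]
near $t_0$ for some $\lambda\in\RR$. This contradicts Lemma \ref{greenind}.
\end{proof}

\subsection{The main theorem}

The remaining ingredient is the following proposition, which we prove in \S\ref{congruent}.

\begin{proposition}\label{typeIII}
Let $a\ne b$, $a'\ne b'$ and $\{a,b\}\ne\{a',b'\}$. Assume that $a\equiv b$ and $a'\equiv b'$ modulo $p$. There are only finitely many $c$ at which both $(a,b)$ and $(a',b')$ have a collision of offset $0$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{Main}]
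Any parameter with an orbit relation among points of $A$ is algebraic. Case (1) follows from Theorem \ref{BDthm}(3), and case (2) from Theorem \ref{Mixed}.

For case (3), suppose that two different pairs $(a,b)$ and $(a',b')$ have collisions at infinitely many parameters $c_i$, with offsets $k_i$ and $k_i'$. Assume first that $k_i\to\infty$ along a subsequence. Then $\hhat_{c_i}(b)\to0$ by \eqref{offset}. If $b\notin\{a',b'\}$, this contradicts Theorem \ref{Mixed}. If $\{a',b'\}=\{b,u\}$, then $u\ne a$, and $a$ collides with $u$; this again contradicts Theorem \ref{Mixed}. The same argument applies to $k_i'$.

We may therefore assume that the offsets are fixed, that the levels $n,n'$ tend to infinity, and that the roots of unity $\zeta,\zeta'$ in \eqref{coll} are fixed. Both equations \eqref{coll} hold at all conjugates of $c_i$ over $\QQ(\zeta,\zeta')$.

The two collisions have the same type. Indeed, by Lemma \ref{types}, only type I gives non-integral parameters. Moreover, for type II and large $i$, some conjugate of $c_i$ has large degree over $\QQ_p^\ur(\zeta)$, and this is incompatible with type III. Types II and III are ruled out by Propositions \ref{typeII} and \ref{typeIII}.

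Suppose finally that both collisions have type I. Then $v(1-\zeta)/d^n=v(1-\zeta')/d^{n'}$. The ratio $v(1-\zeta)/v(1-\zeta')$ lies strictly between $1/d$ and $d$. So $n=n'$, and $\zeta,\zeta'$ have the same order. The polynomials $x_n(a)-\zeta x_n(b)$ and $x_n(a')-\zeta'x_n(b')$ are irreducible over $\QQ(\zeta)$ and have a common root. They are therefore proportional, which contradicts Lemma \ref{polyind} for large $n$.
\end{proof}

\section{Collisions between congruent points}\label{congruent}

In this section we prove Proposition \ref{typeIII}. Suppose that there is a sequence of distinct parameters $c=c_i$ with
\[
x_n(a;c)=\zeta x_n(b;c),\qquad x_{n'}(a';c)=\zeta'x_{n'}(b';c),
\]
where $\zeta,\zeta'\ne1$ are fixed and the levels $n,n'$ tend to infinity. We suppress the index $i$, take it large, and pass to subsequences freely. The notation $O(1)$ and the word ``bounded'' refer to $i\to\infty$. We embed $\Qbar$ in $\Qbar_p$; this embedding may depend on $i$, but is fixed on the $d$-th roots of unity. Quantities attached to the second collision are primed.

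\subsection{A nearby postcritically finite parameter}\label{nearby}

The reduction of $f_c$ is a bijection of a finite field, so $0$ is periodic for it, say of exact period $m$. By \eqref{cong} and Hensel's lemma, there is $c_0\in\OO$ with $\bar c_0=\bar c$ and $x_m(0;c_0)=0$. Put
\[
\epsilon=c-c_0,\qquad f=f_{c_0},\qquad y_j(u)=f^j(u).
\]
Let $o\in\{0,\dots,p-1\}$ be the residue of $a$ and $b$. By Lemma \ref{types}(III), we have $v(y_n(o))\ge1$. Let $r\in[1,m]$ be the least positive integer with $v(y_r(o))\ge1$, and write
\[
n=r+em,\qquad N=d^e.
\]
The point $z=y_{m-r}(0)$ of the critical cycle satisfies $z\equiv o\pmod p$ and $f^r(z)=0$. If $o=0$, then $r=m$ and $z=0$.

For an integer $u\equiv o\pmod p$, write $x_j(u;c)=y_j(u)+\epsilon Q_j(u)$, where
\[
Q_1=1,\qquad Q_{j+1}=1+\sigma_jQ_j,\qquad\sigma_j(u)=\sum_{l=0}^{d-1}x_j(u;c)^l\,y_j(u)^{d-1-l}.
\]
Since $v(\sigma_j)>0$, each $Q_j$ is a unit. As $x_n(b;c)$ and $y_n(b)$ both have valuation at least $1$, it follows that $v(\epsilon)\ge1$, and then that $v(\sigma_j)\ge1$. By \eqref{cong}, $v(\sigma_j(u)-\sigma_j(u'))\ge j+1$ whenever $u\equiv u'\pmod p$. Induction on $j$ gives
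\begin{equation}\label{Q}
v\bigl(Q_j(u)-Q_j(u')\bigr)\ge j\qquad(u\equiv u'\equiv o\bmod p).
\end{equation}
The collision of $a$ and $b$ can thus be rewritten as
\begin{equation}\label{E}
E:=\frac{y_n(a)-\zeta y_n(b)}{1-\zeta}=-\epsilon\,Q_n(a)(1+\theta),\qquad v(\theta)\ge n-1.
\end{equation}
In particular, $v(E)=v(\epsilon)=v(E')$.

\begin{lemma}\label{generic}
The embeddings can be chosen so that $[\FF_p(\bar c):\FF_p]\to\infty$.
\end{lemma}

\begin{proof}
By Lemma \ref{types}(III), distinct conjugates of $c$ over the field of $d$-th roots of unity have distinct reductions. So the lemma holds if the degree of $c$ is unbounded.

Suppose that the degree is bounded. Then $m$ is bounded. Since $f^m(y)\in y^d\OO$ for $y\in\OO$, we have $v(y_n(a)),v(y_n(b))\ge d^e$. Hence $v(\epsilon)\ge d^e-1$, where $e\ge n/m-1$. The algebraic integer $x_m(0;c)$ is nonzero for large $i$, and it has valuation at least $v(\epsilon)$. But by Lemma \ref{types}(III), the logarithm of the absolute value of its norm is $O(n)$. This is a contradiction.
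\end{proof}

We fix such embeddings. Then any nonzero polynomial over $\FF_p$ is nonzero at $\bar c$ for large $i$. In particular $r\to\infty$. Moreover,
\begin{equation}\label{classes}
|r-r'|\to\infty\qquad\text{if }o\ne o',
\end{equation}
because $S_{|r-r'|}(\bar c)=\pm(o-o')$ by \eqref{cong}.

\subsection{Linearization}

For a unit $y\in\OO$ and $\delta\in p^2\OO$, the binomial theorem and the equality $v\binom dj=\kappa-v(j)$ give
\begin{equation}\label{linear}
(y+\delta)^d-y^d=dy^{d-1}\delta\,(1+\eta),\qquad v(\eta)\ge v(\delta)-1.
\end{equation}
For $u\in o+p\OO$, define
\[
\ell(u)=y_r(u)/\Pi,\qquad\Pi=\prod_{j=1}^{r-1}d\,y_j(o)^{d-1}.
\]
Then $v(\Pi)=\kappa(r-1)$ and $\ell(z)=0$. Applying \eqref{linear} along the orbits, we get
\begin{equation}\label{ell}
\ell(u)-\ell(u')\in(u^d-u'^d)(1+p\OO)\qquad(u,u'\in o+p\OO).
\end{equation}

Let $\tau\in\bar\FF_p$ be the $p$-th root of $-\bar c$. Its degree over $\FF_p$ also tends to infinity.

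\begin{lemma}\label{size}
Let $u\equiv o\pmod p$ be a fixed integer. If $o=0$, then $v(\ell(u))=d\,v(u)$. If $o\ne0$, then $v(\ell(u))=\kappa+1$; if moreover $p=2$, then $\ell(u)/2d$ has reduction $\tau+\tau^2$.
\end{lemma}

\begin{proof}
By \eqref{ell}, $\ell(u)\in(u^d-z^d)(1+p\OO)$. This settles the case $o=0$.

Let $o\ne0$. Let $y$ and $z_1$ be the predecessors of $0$ and $z$ in the critical cycle. Then $z=z_1^d-y^d$, so $z_1\equiv y+o\pmod p$, and
\[
z\equiv(y+o)^d-y^d\pmod{p^2}.
\]
For $0<j<d$, the coefficient $\binom dj$ has valuation $1$ exactly when $d/p$ divides $j$, and larger valuation otherwise. Also $\bar y^{d/p}=\tau$. Hence $(z-u)/p$ reduces to $g(\tau)$, for a fixed polynomial $g\in\FF_p[X]$ of degree $p-1$. So $v(z-u)=1$. For odd $p$, this gives $v(z^d-u^d)=\kappa+1$.

For $p=2$, write $z=u(1+2h)$, so that $\bar h\in\tau+\FF_2$. Then use the congruence $(1+2h)^d\equiv1+2d(h+h^2)\pmod{4d}$.
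\end{proof}

For distinct fixed integers $u,u'\equiv o\pmod p$, put
\[
\lambda(u,u')=\min\bigl(v(\ell(u)),v(\ell(u'))\bigr).
\]
This is finite and bounded, by Lemma \ref{size}. We write $\lambda=\lambda(a,b)$ and $\lambda'=\lambda(a',b')$.

\begin{lemma}\label{powers}
For such $u,u'$ we have
\[
v\bigl(\ell(u)^N-\ell(u')^N\bigr)\le N\lambda(u,u')+v(N)+O(1).
\]
If $p=2$, then $v(\ell(u)^N+\ell(u')^N)$ equals $N\lambda(u,u')+1$ when $v(\ell(u))=v(\ell(u'))$, and $N\lambda(u,u')$ otherwise.
\end{lemma}

\begin{proof}
We may assume that $\rho=\ell(u)/\ell(u')$ is a unit. By \eqref{ell}, $v(\rho-1)$ is bounded. For odd $p$, we have $v(\rho^N-1)\le v(N)+v(\rho-1)$, because $\rho\in\OO$.

Let $p=2$. If $o=0$, then $v(u)=v(u')$, and \eqref{ell} gives $\rho\equiv1\pmod8$. If $o=1$, then $4d$ divides $u^d-u'^d$, so $(\rho-1)/2$ reduces to $0$ or to $1/(\tau+\tau^2)$. In every case $v(\rho+1)=1$. It follows that $v(\rho^{2^j}+1)=1$ for all $j\ge0$, and that $v(\rho^N-1)=v(N)+v(\rho-1)$.
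\end{proof}

We next follow the orbits through their later returns to the residue class of $0$. Put $\omega=\prod_{j=1}^{m-1}d\,y_j(0)^{d-1}$, so that $v(\omega)=\kappa(m-1)$. For $y\in p\OO$, \eqref{linear} gives
\[
f^m(y)=f^{m-1}(c_0+y^d)=\omega y^d(1+\eta),\qquad v(\eta)\ge d\,v(y)-1.
\]
Apply this $e$ times, starting from $y_r(u)=\Pi\,\ell(u)$, which has valuation at least $r+1$. The $j$-th error has valuation at least $d^j(r+1)-1\ge r+\kappa j$, and the corresponding factor is raised to the power $d^{e-j}$. Therefore
\[
y_n(u)=\Gamma\,\ell(u)^N(1+\eta_u),\qquad v(\eta_u)\ge v(N)+r,
\]
where $\Gamma=\omega^{(N-1)/(d-1)}\Pi^N$. It follows that
\begin{equation}\label{W}
v(E/\Gamma-W)\ge N\lambda+v(N)+r-1,\qquad\text{where }W=\frac{\ell(a)^N-\zeta\ell(b)^N}{1-\zeta}.
\end{equation}

We claim that
\begin{equation}\label{vW}
N\lambda-1\le v(W)\le N\lambda.
\end{equation}
For $\zeta=-1$ this is Lemma \ref{powers}. Otherwise $0<v(1-\zeta)<1$. The two terms in $W=\ell(b)^N+(\ell(a)^N-\ell(b)^N)/(1-\zeta)$ then have different valuations, and \eqref{vW} follows.

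\subsection{Comparing the two collisions}

\begin{lemma}\label{samelevel}
We have $o=o'$ and $n=n'$.
\end{lemma}

\begin{proof}
By \eqref{E}, \eqref{W} and \eqref{vW},
\[
v(\epsilon)+\frac{\kappa m}{d-1}=\kappa N\Bigl(r+\frac m{d-1}+O(1)\Bigr),
\]
and the same holds with $N',r'$ in place of $N,r$. If $N'\ge dN$, we obtain $r\ge dr'+m-O(1)$. This is impossible, since $r\le m$ and $r'\to\infty$. By symmetry $N=N'$, and then $r-r'=O(1)$. By \eqref{classes}, $o=o'$. Hence $r=r'$ and $n=n'$.
\end{proof}

This lemma applies to any two pairs with collisions of type III along our sequence. Suppose that $\zeta=\zeta'$ and $a=a'$. Then $b\ne b'$ and $x_n(b;c)=x_n(b';c)$. So $(b,b')$ has a collision of type III and level less than $n$, contrary to the lemma. The same applies to $b=b'$. Thus
\begin{equation}\label{distinct}
a\ne a'\text{ and }b\ne b'\qquad\text{if }\zeta=\zeta'.
\end{equation}

We now have $\Gamma=\Gamma'$ and $v(W)=v(W')$, so $|N\lambda-N\lambda'|\le1$. By \eqref{Q} and \eqref{E}, $v(E-E')\ge v(E)+n-1$. Also $n\ge r+v(N)$, since $m\to\infty$. Combining these facts with \eqref{W}, we arrive at
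\begin{equation}\label{key}
v(W-W')\ge N\lambda+v(N)+r-2.
\end{equation}
Since $r\to\infty$, this says that $W$ and $W'$ are extremely close. We show that they cannot be.

\subsection{The case $(\zeta,\zeta')\ne(-1,-1)$}

By symmetry we may assume that $\zeta\ne-1$. The values of $\ell$ lie in $\QQ_p^\ur$, which is linearly disjoint from the field of $d$-th roots of unity. So if a fixed $\QQ$-linearly independent family in that field has a linear combination over $\QQ_p^\ur$ of valuation at least $V$, then every coefficient has valuation at least $V-O(1)$.

Suppose that $\zeta'\ne\zeta^{\pm1}$. We claim that $1/(1-\zeta)\notin\QQ+\QQ/(1-\zeta')$. This is clear if $\zeta'=-1$. Otherwise, taking imaginary parts in a relation gives
\[
\frac{1+\zeta}{1-\zeta}=q\,\frac{1+\zeta'}{1-\zeta'}\qquad\text{with }q\in\QQ.
\]
Both fractions are units away from $p$ and have valuation in $(-1,0]$ at $p$. So $q=\pm1$, which gives $\zeta'=\zeta^{\pm1}$. This proves the claim. By \eqref{key}, the coefficient $\ell(a)^N-\ell(b)^N$ of $1/(1-\zeta)$ in $W-W'$ has valuation at least $N\lambda+v(N)+r-O(1)$. This contradicts Lemma \ref{powers}.

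So, exchanging $a'$ and $b'$ if necessary, we have $\zeta'=\zeta$. Since $1$ and $\zeta$ are linearly independent over $\QQ$, both $\ell(a)^N-\ell(a')^N$ and $\ell(b)^N-\ell(b')^N$ have valuation at least $N\lambda+v(N)+r-O(1)$. One of $\lambda(a,a')$ and $\lambda(b,b')$ is at most $\lambda$. In view of \eqref{distinct}, this again contradicts Lemma \ref{powers}.

\subsection{The case $\zeta=\zeta'=-1$}

Here $p=2$. The two members of each pair play symmetric roles, so by \eqref{distinct} the integers $a,b,a',b'$ are distinct. Write $\sum^\pm X_u$ for $X_a+X_b-X_{a'}-X_{b'}$. Then \eqref{key} becomes
\begin{equation}\label{key2}
v\Bigl(\sum\nolimits^\pm\ell(u)^N\Bigr)\ge N\lambda+v(N)+r-1.
\end{equation}

Put $L_u=\ell(u)-\ell(o)$ and $\delta_u=u^d-o^d$. The $\delta_u$ are distinct and non-negative. For fixed $J\ge2$, \eqref{linear} shows that $L_u$ is congruent modulo $2^J$ to the value at $c_0$ of the rational function
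\[
L_{u,J}(t)=\frac{x_J(u)-x_J(o)}{\prod_{j=1}^{J-1}d\,x_j(o)^{d-1}}=\delta_u+\frac{d^{J-1}-1}2\,\delta_u^2\,t^{-1}+O(t^{-2}).
\]
The last expression is its expansion at $t=\infty$.

\begin{lemma}\label{gauss}
Let $H$ be a fixed polynomial over $\ZZ$ in four variables $X_u$. Suppose that $H$ and $H^*=\sum_uX_u^2\,\partial H/\partial X_u$ do not both vanish at $\delta=(\delta_u)$. Then $v(H(L))$ is bounded. Moreover, for a fixed large $J$, we have $H(L)\in H_J(c_0)(1+2\OO)$, where $H_J(t)=H\bigl((L_{u,J}(t))_u\bigr)$.
\end{lemma}

\begin{proof}
The first two coefficients in the expansion of $H_J$ at $\infty$ are $H(\delta)$ and $\frac12(d^{J-1}-1)H^*(\delta)$. Write $H_J=2^wP/Q$ with $P,Q\in\ZZ[t]$, $Q$ monic and $\bar P\ne0$. Every coefficient of the expansion is divisible by $2^w$. So $w$ is bounded above independently of $J$, and we may fix $J>w$. By Lemma \ref{generic}, $v(H_J(c_0))=w$ for large $i$. Since $H(L)\equiv H_J(c_0)\pmod{2^J}$, the lemma follows.
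\end{proof}

The hypothesis holds for $H=\sum^\pm X_u^j$, for every $j\ge1$. Indeed, if $\sum^\pm\delta_u^j=0$, then one pair is nested strictly inside the other, and $\sum^\pm\delta_u^{j+1}\ne0$ by strict convexity. It also holds for $H=X_aX_b-X_{a'}X_{b'}$ when no $\delta_u$ is zero, because a pair is determined by its sum and product.

\medskip
{\bf Case 1:} $o=0$.

\smallskip
Here $\ell(u)=L_u$. If $N$ is bounded, then \eqref{key2} contradicts Lemma \ref{gauss}. So let $N\to\infty$. Then $\lambda=\lambda'$, and we may assume that $v(\ell(a))=v(\ell(a'))=\lambda$. Since $v(W)=v(W')$, Lemma \ref{powers} shows that $v(\ell(b))$ and $v(\ell(b'))$ are either both greater than $\lambda$ or both equal to $\lambda$.

In the first case, \eqref{key2} gives
\[
v\bigl(\ell(a)^N-\ell(a')^N\bigr)\ge N\lambda+\min\bigl(N,\,v(N)+r-1\bigr),
\]
contrary to Lemma \ref{powers}.

In the second case, no $\delta_u$ is zero, and $\rho_u=\ell(u)/\ell(a)\equiv1\pmod8$ for each $u$. Hence $\rho_u^N\equiv1+N\log\rho_u\pmod{N^2}$. By \eqref{key2}, $v(\sum^\pm\log\rho_u)\to\infty$. So $v(L_aL_b-L_{a'}L_{b'})\to\infty$, contrary to Lemma \ref{gauss}.

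\medskip
{\bf Case 2:} $o=1$.

\smallskip
Put
\[
M_1=\sum\nolimits^\pm L_u,\qquad M_2=L_aL_b-L_{a'}L_{b'}.
\]
By Lemma \ref{gauss}, $v(M_1)$ is bounded. If $N=1$, this already contradicts \eqref{key2}. So let $N\ge2$.

Put $Y_u=L_u/\ell(1)$. By \eqref{ell}, $L_u\in\delta_u(1+2\OO)$, and $4d$ divides $\delta_u$. So $Y_u\in2\OO$ by Lemma \ref{size}. Let $e_1=Y_a+Y_b$ and $e_2=Y_aY_b$, define $e_1',e_2'$ likewise, and set
\[
\Delta_1=e_1-e_1'=M_1/\ell(1),\qquad\Delta_2=e_2-e_2'=M_2/\ell(1)^2.
\]
We claim that
\begin{equation}\label{AB}
\frac1N\sum\nolimits^\pm(1+Y_u)^N=A\Delta_1-B\Delta_2,
\end{equation}
with $A,B\in\OO$ satisfying $A\equiv1+\Delta_1/2$ and $B\equiv1$ modulo $2$.

The left side is the sum over $j\ge1$ of $\frac1j\binom{N-1}{j-1}\sum^\pm Y_u^j$. The term $j=1$ is $\Delta_1$. The term $j=2$ is $(N-1)\bigl((e_1-\Delta_1/2)\Delta_1-\Delta_2\bigr)$. For $j\ge3$, the power sum $Y_a^j+Y_b^j$ is a polynomial over $\ZZ$ in $e_1,e_2$ of weight $j$, so
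\[
\sum\nolimits^\pm Y_u^j\in2^{j-1}\Delta_1\OO+2^{j-2}\Delta_2\OO.
\]
Thus the $j$-th term lies in $2\Delta_1\OO+2\Delta_2\OO$ when $j\ge3$ and $j\ne4$. The same holds for $j=4$, by the formula $Y_a^4+Y_b^4=e_1^4-4e_1^2e_2+2e_2^2$. This proves \eqref{AB}.

The reduction of $M_1/4d$ lies in $\FF_2$. So by Lemma \ref{size}, $\Delta_1/2$ reduces to $0$ or to $1/(\tau+\tau^2)$, and $A$ is a unit. By \eqref{key2}, the expression \eqref{AB} has valuation at least $r-1$, while $v(\Delta_1)$ is bounded. Hence $v(\Delta_1)=v(\Delta_2)\ge2$. It follows that $A\equiv1$ and $\Delta_2/\Delta_1\equiv1$ modulo $2$, that is,
\[
\frac{\ell(1)}{2d}\equiv\frac{M_2}{2dM_1}\pmod2.
\]
By Lemma \ref{size}, the left side reduces to $\tau+\tau^2$.

The valuations of $M_1$ and $M_2$ are bounded. So we may replace $M_1$ and $M_2$ by the values at $c_0$ of the corresponding functions $H_J$, for a fixed large $J$, without changing the reduction of the right side. That reduction is therefore $g(\bar c)=g(\tau^2)$, for a fixed rational function $g\in\FF_2(X)$. We obtain
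\[
\tau+\tau^2=g(\tau^2).
\]
The rational function $X+X^2-g(X^2)$ has derivative $1$, so it is not zero. Hence $\tau$ has bounded degree over $\FF_2$, contrary to Lemma \ref{generic}. This completes the proof of Proposition \ref{typeIII}, and with it the proof of Theorem \ref{Main}.
\qed

\end{document}
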